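# The tropical limit of the Ginzburg–Weinstein isomorphism for all compact simple Lie groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Alekseev's paper [A] identifies the dual Poisson–Lie group $K^*$ with $\mathfrak k^*$ for every finite value of the deformation parameter $t$, recovering the Ginzburg–Weinstein (GW) theorem. The group $K^*$ has cluster coordinates. A central question in later work is what these become on $\mathfrak k^*$ as $t\to\infty$. The hope has been to obtain an analogue of the Gelfand–Zeitlin system for every compact group.

We answer this question for the absolute values of the coordinates, using Boalch's GW isomorphism, which is given by Stokes matrices. **The limit exists in every Lie type. It consists of action variables of the polynomial Mishchenko–Fomenko system, and it parametrizes almost all Liouville tori of that system by the points of an explicit convex polyhedral cone.**

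### Previous results

The literature is cited from memory.

* For $U(n)$, Alekseev, Lane and Li [ALL] proved that the Alekseev–Meinrenken GW map tends to the Gelfand–Zeitlin system of Guillemin and Sternberg. They conjectured an analogue for all $K$. That GW map is itself built from the Gelfand–Zeitlin system.
* For general $K$, the Poisson *bracket* has a tropical limit [ABHL]. This gives action-angle charts on large subsets of regular coadjoint orbits [AHLL], but not convergence of GW *maps*.
* Harada and Kaveh, and then Hoffman and Lane [HL], constructed continuous integrable systems with convex images by toric degeneration. These are not identified with polynomial systems or with limits of GW maps.
* For $U(n)$, Xu [X] computed the Stokes map and its limit at a degenerate ("caterpillar") value of its parameter $u$. For regular $u$, Alekseev, Neitzke, Xu and Zhou [ANXZ] conjectured that the growth exponents of the Stokes minors exist generically and are periods. They gave evidence in low rank.

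To my knowledge the theorem below is new even for $SU(n)$ with general $n$.

### Notation

Let $K$ be compact, simple and simply connected. Let $G=KAN$ be its complexification, $B\supset AN$ the Borel subgroup, and $T=K\cap B$. Put $\mathfrak p=i\mathfrak k$, $\mathfrak a=\operatorname{Lie}A$ and $\mathfrak h=\mathfrak a_{\mathbb C}$. The Killing form identifies $\mathfrak a$ with $\mathfrak a^*$ and $\mathfrak p$ with $\mathfrak k^*$. The Hamiltonian vector field of $f$ is $i[\nabla f,X]$.

Let $r$ be the rank, $m$ the number of positive roots, and $M=m+r$. Write $\alpha_i,\omega_i,\rho$ as usual, and $d_i=(\alpha_i,\alpha_i)/2$. Products over $\alpha$ run over positive roots. Weyl group elements are represented in $K$.

For $X\in\mathfrak p$, let $\lambda(X)$ be its dominant conjugate and $\mu(X)$ its projection to $\mathfrak a$. For $g\in G$, define the dominant element $\lambda(g)$ and the element $H(g)$ by $g\in Ke^{\lambda(g)}K$ and $g\in Ke^{H(g)}N$.

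Let $\mathrm{vol}$ be the measure on $\mathfrak p$ obtained by integrating the Liouville measures $\omega^m/((2\pi)^m m!)$ of the orbits against $d\lambda$. It is Lebesgue measure times a function of $\lambda$. "Conull" means of full measure.

**The Stokes map.** Fix a strictly dominant $u\in\mathfrak a$. Let $F_{u,X}$ be the $K$-valued solution of
$$F'(z)=i\Big(\frac{X}{\pi z}-u\Big)F(z),\qquad z>0,\tag{1}$$
with $z^{-iX/\pi}F(z)\to1$ as $z\to0$. Define $C(u,X)\in K$ and $\nu_u(X)\in AN=K^*$ by
$$C(u,X)=\lim_{z\to\infty}e^{izu}z^{-i\mu(X)/\pi}F_{u,X}(z),\qquad K\nu_u(X)=Ke^XC(u,X)^{-1}.$$
Then $X\mapsto\nu_u(tX)$ is a GW isomorphism with parameter $t$.

**The Mishchenko–Fomenko system.** Let $p_1,\dots,p_r$ be homogeneous generators of $\mathbb C[\mathfrak g]^G$, real on $\mathfrak p$. The coefficients of $z^k$, $k<\deg p_j$, in $p_j(X+zu)$ form a map $\Phi_u:\mathfrak g\to\mathbb C^M$.

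A *Liouville torus* is a connected component of a fibre of $\Phi_u|_{\mathfrak p}$ along which $\Phi_u$ is a submersion. It is a Lagrangian torus $L$ in a regular orbit $O$. These tori form a manifold $\mathcal L$, and $[X]$ denotes the torus through $X$. A class in $H_2(O,L;\mathbb Z)$ defines a function $\frac1{2\pi}\int\omega$ on nearby tori. We call such functions *periods*.

**The cone.** Let $V_j$ be the fundamental representation with unit highest vector $v_j$, and put $\Delta_{j,w}(g)=\langle gwv_j,v_j\rangle$. Fix a reduced word $w_0=s_{i_1}\cdots s_{i_m}$ and put $w_k=s_{i_1}\cdots s_{i_k}$ for $1\le k\le m$. When the running index $k$ is $0$, $w_k$ means the identity.

Up to constant phases there are $M$ distinct functions $\Delta_{j,w_k}$, $0\le k\le m$. They identify an open subset of $B$ with $(\mathbb C^*)^M$ [BFZ]. Thus every nonzero regular function on $B$ is a Laurent polynomial $f=\sum c_I\Delta^I$. Put
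$$f^{\rm trop}(y)=\max_{c_I\ne0}I\cdot y,\qquad y\in\mathbb R^M.$$

Define $h_k(y)\in\mathfrak a$ by requiring $(\omega_j,h_k)$ to be the coordinate of $y$ belonging to $\Delta_{j,w_k}$. The equations
$$h_k-h_{k-1}=a_k\alpha_{i_k},\qquad \lambda=h_m$$
define linear coordinates $(\lambda,a_1,\dots,a_m)$ on $\mathbb R^M$. Let $\mathcal C$ be the convex polyhedral cone on which $\lambda$ is dominant and
$$a_k+(h_{k-1},\alpha_{i_k}^\vee)\ge0\quad\text{for all }k,\tag{2}$$
$$f^{\rm trop}(y)\le(\omega_j,\lambda)\quad\text{for all }j\text{ and all nonzero matrix coefficients }f\text{ of }V_j|_B.\tag{3}$$
The inequalities (3) include the Berenstein–Kazhdan inequalities, which describe the extended string cone in [ABHL]. We use only the definition just given.

### The result

**Theorem.** *For every $K$, every strictly dominant $u$ and every reduced word, there are an open conull union of Liouville tori $\mathfrak p^\circ\subset\mathfrak p$ and a real-analytic map*
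$$y=(\lambda,a_1,\dots,a_m):\mathfrak p^\circ\to\mathcal C,$$
*with first component $\lambda(X)$, having the following properties.*

**(A)** *For every nonzero regular function $f$ on $B$,*
$$t^{-1}\log|f(\nu_u(tX))|\longrightarrow f^{\rm trop}(y(X))\qquad(t\to+\infty)$$
*in measure on bounded sets.*

**(B)** *For every $X\in\mathfrak p^\circ$, the upper limit of the left side is at most $f^{\rm trop}(y(X))$. Equality holds for almost every $X$.*

**(C)** *Each $a_k$ is locally a period. The Hamiltonian flows of $a_1,\dots,a_m$ define a free action of $(\mathbb R/2\pi\mathbb Z)^m$ on $\mathfrak p^\circ$ whose orbits are the Liouville tori.*

**(D)** *Each nonempty fibre of $y$ is exactly one Liouville torus. The image of $y$ is open and conull in $\mathcal C$.*

This establishes, in the sense of (A) and (B), the action-variable part of the conjecture of [ALL]. In the same sense it proves that Stokes exponents are periods, here expressed as action integrals. I do not prove locally uniform convergence, convergence of phases, or continuity of $y$ outside $\mathfrak p^\circ$. I also do not identify the cycles with those proposed in [ANXZ].

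The proof moves $u$ to a wall of the Weyl chamber by an isomonodromic deformation. For large $t$ this motion is adiabatic, so it preserves periods. On the wall an $SU(2)$ symmetry appears and gives raising operators on tori. These operators determine the limit.

The use of walls is borrowed from the construction of crystals on Bethe vectors in [HKRW]. Section 3 borrows from Lu's coordinates on Schubert cells and Kamnitzer's description of Mirković–Vilonen polytopes.

## 2. Quoted results

**(Q1) Stokes data** [Bo]. The map $\nu_u$ is a Poisson diffeomorphism onto $AN$, equipped with a constant multiple of its standard Poisson structure, and $H(\nu_u(X))=\mu(X)$. The element $e^{-\mu(X)}\nu_u(X)$ is a Stokes multiplier of (1), and extends holomorphically to all $X\in\mathfrak g$.

Let $u(s)$ be a path in the open chamber, and let $D_s=\mathrm{ad}_{u(s)}^{-1}\mathrm{ad}_{u'(s)}$, taken to be zero on $\mathfrak h$. Then $\nu_{u(s)}(tX(s))$ is constant along solutions of the isomonodromy equation
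$$dX/ds=t\,W_s(X),\qquad W_s(X)=\tfrac i\pi[D_sX,X].\tag{4}$$

**(Q2) Argument shift** (Kostant; Mishchenko–Fomenko; [Bol]). The set $\mathfrak g_{\rm sing}$ of nonregular elements has codimension 3. It is exactly the set where the $dp_j$ are dependent. The components of $\Phi_u$ Poisson commute. For regular $u$, the critical set of $\Phi_u$ is $\mathfrak g_{\rm sing}+\mathbb Cu$.

**(Q3) Arnold–Liouville theory.** Periods are analytic. Modulo linear functions of $\lambda$, they form a lattice isomorphic to $H_1(L;\mathbb Z)$. A basis $J_1,\dots,J_m$ generates a free torus action, $(\lambda,J)$ are local coordinates on $\mathcal L$, and $\mathrm{vol}$ projects to $d\lambda\,dJ$. For a smooth family of integrable systems with parameter $s$, the derivative $\partial_sJ(s,X)$ of a period has mean zero on each torus.

**(Q4) Integration formulas.** The orbit through $\lambda$ has volume $\prod(\lambda,\alpha)/(\rho,\alpha)$. The Liouville measure of the dressing orbit $\{Ke^\lambda k\}\subset K\backslash G\cong AN$ is proportional to $e^{-2(\rho,H(e^\lambda k))}dk$ [AMW].

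Normalize Haar measures by $\int_Kdk=1$ and $\int_Ne^{-4(\rho,H(nw_0))}dn=1$. Harish-Chandra's formulas [GV] give
$$\int_Ke^{-2(\rho,H(e^\lambda k))}dk=\prod\frac{(\alpha,\lambda)}{\sinh(\alpha,\lambda)},\qquad dn\,dH=\prod\big(2\sinh(\alpha,\lambda)\big)^2d\lambda\,dk,$$
where $Kne^H=Ke^\lambda k$.

We write $f_t\approx f'_t$ if the difference tends to zero in measure on bounded sets. Such a relation remains true after substituting injective, $t$-dependent maps that preserve $\mathrm{vol}$ and $\lambda$.

## 3. The distribution of the Stokes data

Put $g_t=\nu_u(tX)$ and $y_t(X)=t^{-1}\log|\Delta(g_t)|\in\mathbb R^M$. Let $V_{j,w}=\operatorname{span}(Nwv_j)$ be the Demazure module.

**Proposition 1.** *Let $U$ be a ball whose closure lies in the open chamber. The image of $\mathrm{vol}|_{\{\lambda\in U\}}$ under $y_t$ converges weakly to $d\lambda\,da$ on $\mathcal C\cap\{\lambda\in U\}$. Moreover,*
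$$t^{-1}\log|\Delta_{j,w}(g_t)|\approx t^{-1}\log\big\|g_t|_{V_{j,w}}\big\|.\tag{5}$$

*Proof.* **Step 1: an exact formula.** Write $g=ne^H$, and put $\beta_k=w_{k-1}\alpha_{i_k}$ and $x_k=w_kH(gw_k)$. Factor $n=n_1\cdots n_m$, with $n_k$ in the root subgroup of $\beta_k$ and with coordinate $z_k$.

Since $w_k^{-1}\beta_l>0$ for $l>k$, the element $H(nw_k)$ depends only on $z_1,\dots,z_k$. The Iwasawa decomposition in $SL_2$ gives, successively,
$$x_{k-1}-x_k=\ell_k\beta_k,\qquad e^{(\beta_k,\beta_k)\ell_k}=1+|\zeta_k|^2,\qquad \zeta_k=e^{-\sum_{l<k}\ell_l(\beta_l,\beta_k)}(z_k+z_k'),$$
where $z_k'$ depends only on the earlier coordinates. We have
$$(\beta_l,\beta_l)+2\sum_{k>l}(\beta_k,\beta_l)=2(\rho,\beta_l),\qquad(\rho,H(nw_0))=\sum_k\ell_k(\rho,\beta_k).$$
The triangular change of variables therefore gives
$$dn=\prod2(\rho,\alpha)\cdot e^{2(\rho,H(nw_0))}\,d\ell\,d\theta .$$
Here $\ell\in\mathbb R_{\ge0}^m$, and $d\theta$ is the uniform probability measure on the arguments of the $\zeta_k$. The constant is fixed by the normalization of $dn$.

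Put $\mathrm{vol}'=dH\,d\ell\,d\theta$. By (Q1) and (Q4),
$$(\nu_u)_*\mathrm{vol}=\frac{e^{-2(\rho,H)}\,dn\,dH}{\prod4(\rho,\alpha)\sinh(\alpha,\lambda(g))}=\frac{e^{2(\rho,H(gw_0))}}{\prod2\sinh(\alpha,\lambda(g))}\,\mathrm{vol}'.\tag{6}$$

Define $\tilde y(g)\in\mathbb R^M$ by $h_k(\tilde y)=H(gw_k)/t$. Its coordinates are $t^{-1}\log\|gw_kv_j\|$, and $\ell_k/t$ is the left side of (2) at $\tilde y$. The change from $(H,\ell)/t$ to $(\lambda,a)$ has determinant one. So $\tilde y$ sends $t^{-M}\mathrm{vol}'$ to $d\lambda\,da$ on the region (2).

**Step 2: minors and norms.** In a fixed finite-dimensional normed space of vector-valued polynomials on $N$, the subset of a fixed ball where $|P(n)|<\eta\|P\|$ has measure tending to zero with $\eta$, uniformly in $P\neq0$.

Apply this to $P(n)=\langle ngwv_j,v_j\rangle$, whose norm is comparable to $\|gwv_j\|$. Left multiplication by a bounded $n$ preserves $dn\,dH$ and changes every $H(gw)$ by $O(1)$. It therefore distorts $\mathrm{vol}'$ by a bounded factor. By Fubini's theorem,
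$$t^{-1}\log|\Delta_{j,w}(g)|-t^{-1}\log\|gwv_j\|\to0\tag{7}$$
in $t^{-M}\mathrm{vol}'$-measure on sets where $\tilde y$ is bounded.

By (6), the distribution of $g_t$ for $\lambda(X)\in U$ has the following density with respect to $t^{-M}\mathrm{vol}'$:
$$(1+o(1))\,\mathbf 1_{\lambda(g)\in tU}\prod_j\frac{\|gw_0v_j\|^2}{\|g\|_{V_j}^2}.\tag{8}$$
This density is bounded, and $\tilde y$ is bounded on its support. So (7) also holds for $g_t$.

Next take $P(n)=gnwv_j$, whose norm is comparable to $\|g|_{V_{j,w}}\|$. Right multiplication by a bounded $n$ preserves $H$ and $dn\,dH$, and changes $\lambda(g)$ by $O(1)$. By the middle expression in (6), it distorts that measure by a bounded factor over $tU$. The same Fubini argument, with $U$ slightly enlarged, gives
$$t^{-1}\log\|g_twv_j\|\approx t^{-1}\log\|g_t|_{V_{j,w}}\|.$$
This proves (5).

**Step 3: the limit of (8).** By (7), $t^{-1}\log|\Delta(g)|$ is asymptotically Lebesgue distributed on the region (2). Discard small neighbourhoods of the finitely many hyperplanes on which two relevant monomials have equal size. Each matrix entry of $g$ in a weight basis of $V_j$ is then dominated by one monomial.

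If (3) fails, the product in (8) tends to zero. If (3) holds, the corner entry $\Delta_{j,w_0}$ exponentially dominates every other entry, because the other entries have different $T\times T$ weights and hence different monomials. In that case the product tends to one, and $\lambda(g)/t-\lambda(\tilde y)\to0$. This proves the weak convergence. ∎

The same dominant-monomial argument now gives
$$t^{-1}\log|f(g_t)|\approx f^{\rm trop}(y_t)\tag{9}$$
for every nonzero regular $f$. Also $\lambda(y_t)\approx\lambda(X)$, by (5) for the longest element. Finally, (5), (9) and continuity imply
$$\max\{f^{\rm trop}(y):0\neq f=\langle\,\cdot\,v,v'\rangle,\ v\in V_{j,w_k},\ v'\in V_j\}=(\omega_j,h_k(y))\quad(y\in\mathcal C).\tag{10}$$

## 4. Adiabatic transport to a wall

### Two lemmas on the integrable system

Let $\xi\in\mathfrak h$ be regular. The gradients $\nabla p_j(\xi)$ form a basis of $\mathfrak h$. By equivariance of the gradient, the Hessian of $p_j$ at $\xi$ preserves $\mathfrak h$ and acts on $\mathfrak g_\alpha$ by $\alpha(\nabla p_j(\xi))/\alpha(\xi)$.

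Expand $p_j(X+zu)$ at $z=\infty$. For regular $u$, this shows that $\mu$ is a linear function of $\Phi_u$. It also shows that $(\mathrm{ad}_u^{-1}\mathrm{ad}_vX,X)$ is a polynomial in $\Phi_u$ for every $v\in\mathfrak a$. Hence $W_s$ is Hamiltonian and generates a linear flow on each Liouville torus of $\Phi_{u(s)}$.

For $Y\in\mathfrak p$ orthogonal to $\mathfrak a$, let $Y_\alpha$ be its component in $\mathfrak g_\alpha+\mathfrak g_{-\alpha}$.

**Lemma 2.** *Suppose at most one positive root vanishes on $u\in\mathfrak a$, and let $\mu\in\mathfrak a$ be generic. Then $\eta^{-2}(\Phi_u(\mu+\eta Y)-\Phi_u(\mu))$ is polynomial in $\eta$. Its value at $\eta=0$ is an injective linear function of $(|Y_\alpha|^2)_{\alpha>0}$.*

*Proof.* The term linear in $Y$ vanishes. By the Hessian formula, the quadratic terms are linear in the $|Y_\alpha|^2$ and determine the rational function
$$z\mapsto\sum_{\alpha>0}\frac{|Y_\alpha|^2\,\alpha}{\alpha(\mu+zu)}.$$
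For generic $\mu$ the denominators are pairwise nonproportional. So this function determines every $|Y_\alpha|^2$. ∎

The next lemma is what excludes separatrix crossings.

**Lemma 3.** *Let $u\in\mathfrak a$ be regular, and let $\Sigma_u\subset\mathbb C^M$ be the Zariski closure of the critical values of $\Phi_u$. Then $\mathfrak p\cap\Phi_u^{-1}(\Sigma_u)$ has real codimension at least two. In particular, $\mathcal L$ is connected.*

*Proof.* Let $S=\{(X,z)\in\mathfrak g\times\mathbb C:X+zu\in\mathfrak g_{\rm sing}\}$. Stratify $S$ and apply the algebraic Sard theorem. We obtain a subvariety $\Sigma'\subset\Sigma_u$ of dimension at most $M-2$ such that:

* $\Sigma_u\setminus\Sigma'$ is a smooth hypersurface contained in the image of $S$;
* for every $(X,z)\in S$ over a point $q\in\Sigma_u\setminus\Sigma'$, the image of $d\Phi_u(X)$ contains $T_q\Sigma_u$.

At such a pair there is a nontrivial relation $\sum c_j\,dp_j(X+zu)=0$. Regard tangent vectors to $\mathbb C^M$ as tuples of polynomials $\dot q_j$ of degree less than $\deg p_j$. Then $\dot q\mapsto\sum c_j\dot q_j(z)$ spans the conormal line of $\Sigma_u$ at $q$. Since all $\deg p_j\ge2$, this line determines $z$. Thus $z$ depends only on $q$. If $q$ is real, conjugation with respect to $\mathfrak p$ shows that $z$ is real.

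Now suppose $X'\in\mathfrak p$ lies over such a $q$. The element $X'+zu\in\mathfrak p$ is semisimple and has the same invariants as a nonregular element. It is therefore nonregular. Hence
$$\mathfrak p\cap\Phi_u^{-1}(\Sigma_u)\subset(\mathfrak g_{\rm sing}+\mathbb Cu)\cup\Phi_u^{-1}(\Sigma').$$
The first set on the right has complex codimension at least two. So does the second, because $\Phi_u$ is a submersion off the first. Their real points have real codimension at least two. ∎

### The system on a wall

Fix a simple root $\alpha_i$, with subgroup $K_i\cong SU(2)$. Choose a generic point $u_0$ of the chamber wall $\alpha_i=0$, and put $v=u-u_0$ and $u(s)=u_0+sv$.

We may assume that the ratios $\alpha(u_0)/\alpha(u)$, $\alpha>0$, are distinct and different from $1$. Indeed, $\alpha/\alpha(u)-\beta/\beta(u)$ vanishes at $u$, so it can vanish on the whole wall only if $\alpha=\beta$.

Let $X^{(i)}$ be the projection of $X$ to $i\operatorname{Lie}K_i\cong\mathbb R^3$. It is $K_i$-conjugate to $\sigma\alpha_i/2$ for some $\sigma\ge0$. Put $\mu_i=(\mu,\alpha_i^\vee)\in[-\sigma,\sigma]$.

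By Lemma 2 we can choose a generically submersive map
$$\Theta_0=(\Psi,\mu_i):\mathfrak p\to\mathbb R^{M-1}\times\mathbb R.$$
Here $\Psi$ includes the $p_j$, and consists of components of $\Phi_{u_0}$ and components of $\mu$ orthogonal to $\alpha_i$. Thus $\Psi$ is $K_i$-invariant.

The same choices at $u(s)$ give a family $\Theta_s$, polynomial in $s$. For $s>0$ it is a linear function of $\Phi_{u(s)}$. By continuity the components of $\Theta_0$ commute. The function $\sigma^2$ commutes with them, so it is constant on their tori.

Let $\mathcal L_0$ be the space of Liouville tori of $\Theta_0$ with $|\mu_i|<\sigma$, and write $[X]_0$ for the torus through $X$. For $s>0$, let $\mathcal L_s$ be the space of Liouville tori of $\Phi_{u(s)}$. Regular tori persist under perturbation, so the $\mathcal L_s$, $0\le s\le1$, form a smooth family.

Call a curve of tori *horizontal* if $\lambda$ and all periods are constant along it. Horizontal transport preserves measure. If $f(s,X)$ is constant on tori, then by (Q3) its derivative along a horizontal curve is the torus average of $\partial_sf$. In particular, transport preserves $\mu$.

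**Lemma 4.** *Horizontal transport from $s=1$ to $s=0$ is a diffeomorphism $\tau_i$ between open conull subsets of $\mathcal L$ and $\mathcal L_0$.*

*Proof.* Take the Zariski closure of the set of pairs $(s,q)$ with $u(s)$ regular and $q$ a critical value of $\Phi_{u(s)}$. All its fibres are proper subvarieties, and all but finitely many equal $\Sigma_{u(s)}$. Let $Q$ be a real polynomial defining its real points, and put $f(s,X)=Q(s,\Phi_{u(s)}(X))$. By Lemma 3, the zero set of $f$ has codimension at least two in $[s_0,1]\times\mathfrak p$, for any $s_0>0$.

Since $f$ has bounded degree in $s$,
$$\int_{s_0}^1\Big|\frac{\partial_sf}{f}\Big|\,ds\le \mathrm{const}\cdot\log\frac{\max_s|f(s,X)|}{\min_s|f(s,X)|}.$$
The minimum is a continuous semialgebraic function of $X$ whose zero set has positive codimension. By Łojasiewicz's inequality, on a ball it is bounded below by $|P(X)|$ for some nonzero polynomial $P$. Since $\log|P|$ is locally integrable, $\partial_sf/f$ is integrable over $[s_0,1]$ times a ball.

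Transport preserves measure and $|X|$. It follows that $\log|f|$ has finite variation along almost every horizontal curve, up to its exit from $\{f\ne0\}$. Such a curve stays in a compact set of regular tori, so it extends over all of $[s_0,1]$.

Every compact subset of $\mathcal L_0$ can be transported for a short time. Hence almost every torus of $\mathcal L_0$ can be transported to $s=1$. The image is conull, because over each ball in $\mathfrak p$ the two spaces have the same finite measure. Openness and smoothness follow from smooth dependence on initial conditions. ∎

**Lemma 5.** *For almost every $s$, the flow of $W_s$ is nonresonant on almost every torus of $\mathcal L_s$.*

*Proof.* The functions $s\mapsto\alpha(v)/\alpha(u(s))$ have distinct poles. So for all but countably many $s$ we can choose $\mu$, generic in the sense of Lemma 2, such that the numbers
$$\alpha(\mu)\alpha(v)/\alpha(u(s)),\qquad\alpha>0,\tag{11}$$
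are rationally independent.

Put $X=\mu+\eta Y$. By Lemma 2 and the implicit function theorem, the torus $\{|Y_\alpha|=1\text{ for all }\alpha\}$ deforms to Liouville tori $L_\eta$ for small $\eta>0$. In the variable $Y$, the field $W_s$ is $\frac i\pi[D_sY,\mu]+O(\eta)$. So its frequencies on $L_\eta$ tend to (11), up to a common factor.

If resonant tori had positive measure, analyticity would give an integer relation among the frequencies on an open set. Since $\mathcal L_s$ is connected, this relation continues analytically to a fixed nonzero integer relation along the family $L_\eta$. Letting $\eta\to0$ gives a contradiction. ∎

Let $\varphi_t^s$ be the flow of (4) from time $1$ to time $s>0$. It preserves $\lambda$ and $\mathrm{vol}$.

**Proposition 6.** *For any positive function $s(t)\to0$, we have $[\varphi_t^{s(t)}X]_0\to\tau_i[X]$ in measure on bounded sets.*

*Proof.* We use the averaging argument of Anosov and Kasuga. Take a smooth compactly supported function on the domain of $\tau_i$. Extend it constantly along horizontal curves, and by zero elsewhere, to a smooth function $\chi(s,X)$ on $[0,1]\times\mathfrak p$. Since $W_s\chi=0$,
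$$\tfrac d{ds}\chi(s,\varphi_t^sX)=(\partial_s\chi)(s,\varphi_t^sX).\tag{12}$$

Fix $s_0>0$. On $[s_0,1]\times\mathfrak p$ put
$$\psi_S=-\int_0^S(1-x/S)\,(\partial_s\chi)\circ e^{xW_s}\,dx.$$
Then
$$\partial_s\chi=W_s\psi_S+\frac1S\int_0^S(\partial_s\chi)\circ e^{xW_s}\,dx.$$
The last term tends to zero in $L^1$ as $S\to\infty$, by Lemma 5 and because $\partial_s\chi$ has zero torus averages.

Along a trajectory of (4), we have $W_s\psi_S=t^{-1}(\frac d{ds}\psi_S-\partial_s\psi_S)$. Its integral over $[s_0,1]$ is $O(1/t)$ for fixed $S$. Integrate (12), use invariance of $\mathrm{vol}$, and let first $t$ and then $S$ tend to infinity. This gives $\chi(s_0,\varphi_t^{s_0}X)\to\chi(1,X)$ in $L^1$.

On $(0,s_0]$, equation (12) bounds the further change by $O(s_0)$, uniformly in $t$. Hence $\chi(0,\varphi_t^{s(t)}X)\to\chi(1,X)$ in $L^1$. As the test function was arbitrary, the proposition follows. ∎

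## 5. Raising operators

Put $\varepsilon=(\sigma-\mu_i)/2$. Suppose $|\mu_i|<\sigma$ and $0<c<\varepsilon$. Define $E^cX=\mathrm{Ad}_kX$, where $k\in K_i$ rotates $X^{(i)}$ along its meridian so as to increase $\mu_i$ by $2c$.

On $X^{(i)}\in\mathbb R^3$ this map preserves volume, by Archimedes' theorem. For fixed $X^{(i)}$ it is orthogonal on the complementary component. So $E^c$ preserves $\mathrm{vol}$. Since $\Theta_0\circ E^c=\Theta_0+(0,2c)$, it induces a map $e^c$ on $\{\varepsilon>c\}\subset\mathcal L_0$. We need two facts about periods.

*The function $\varepsilon$ is a period.* Its flow is the product of two commuting rotations in $K_i$, each equal to $-1$ at time $2\pi$. So the flow is $2\pi$-periodic, and it fixes the points where $\varepsilon=0$. Its orbits through the path $E^cX$, $0\le c\le\varepsilon(X)$, sweep out a disc of area $2\pi\varepsilon(X)$.

*The map $e^c$ and its inverse carry periods to periods plus integer multiples of $c$.* Write a period locally as $J(\Psi,\mu_i)$. The flows of $\Psi$ fix $X^{(i)}$, so the flow of $J$ rotates $X^{(i)}$ about the axis with angular velocity $2\,\partial J/\partial\mu_i$. By periodicity this is an integer, hence locally constant. Since $e^c$ is the flow of $2\,\partial/\partial\mu_i$, the claim follows by continuation in $c$.

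On $\mathcal L$ define
$$\varepsilon_i=\varepsilon\circ\tau_i,\qquad e_i^c=\tau_i^{-1}e^c\tau_i .$$
They inherit both facts. The map $e_i^c$ is defined on an open conull subset of $\{\varepsilon_i>c\}$. It is injective, preserves measure and $\lambda$, and adds $c\alpha_i$ to $\mu$.

Give $K\backslash G$ its $G$-invariant metric.

**Proposition 7.** *There are injective, partially defined maps $T^c_{i,t}$ of $\mathfrak p$, preserving $\mathrm{vol}$ and $\lambda$, with the following properties. On bounded subsets of $\{\varepsilon_i>c\}$ they are defined outside a set of measure tending to zero, and:*

1. *$[T^c_{i,t}X]\to e_i^c[X]$ in measure.*
2. *$K\nu_u(tT^c_{i,t}X)$ is within distance $2$ of $K\nu_u(tX)\kappa$, for some $\kappa\in K_i=SU(2)$ with*
$$t^{-1}\log|\kappa_{21}|\approx-d_i(\varepsilon_i[X]-c).$$

*Proof.* Let $\bar X$ be the projection of $X$ to the centralizer of $u_0$. Put $R(z)=F_{u(s),\bar X}(z)^{-1}F_{u(s),X}(z)$. Solve $[u(s),Z]=X-\bar X$ with $Z$ in the sum of the root spaces other than $\pm\alpha_i$. For bounded $X$, the element $Z$ is bounded uniformly in $s\in[0,1]$. Equation (1) gives
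$$R'=\frac1{\pi z}\big(\mathrm{Ad}_{F_{u(s),\bar X}^{-1}}Z\big)'R+O(z^{-2}),\qquad R'=O(z^{-1}).$$
Integration by parts shows that $R(z)$ has a limit $R_s(X)$, with uniform error $O(1/z)$. Thus $R_s(X)$ is continuous on $[0,1]\times\mathfrak p$. Since $K_i$ fixes $u_0$, the map $R_0$ is equivariant under conjugation by $K_i$. For $s>0$,
$$C(u(s),X)=C(u(s),\bar X)\,R_s(X),$$
and the first factor is the $SU(2)$ connection matrix of $X^{(i)}$.

Choose $0<s(t)\le1/t$ so small that $Ke^{tX}R_{s(t)}(tX)^{-1}$ and $Ke^{tX}R_0(tX)^{-1}$ are within distance $1$ whenever $|X|\le t$. Put
$$\varphi=\varphi_t^{s(t)},\qquad T^c_{i,t}=\varphi^{-1}E^c\varphi.$$
Proposition 6, applied at $X$ and at $T^c_{i,t}X$, gives the assertion about domains and property 1.

Write $X'=\varphi X$ and $X''=E^cX'=\mathrm{Ad}_kX'$. Let $C',C''\in K_i$ be the $SU(2)$ connection matrices for $tX',tX''$ at $u(s(t))$. Isomonodromy and the equivariance of $R_0$ give the distance bound in property 2, with $\kappa=C'k^{-1}C''^{-1}$.

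Let $\xi\in\mathbb C^2$ be a unit eigenvector for the positive eigenvalue of $X'^{(i)}$. Write $C'\xi=(p',q')$ and $C''k\xi=(p'',q'')$. The identity $H\circ\nu=\mu$ for $SU(2)$ says
$$|p'|^2e^{td_i\sigma}+(1-|p'|^2)e^{-td_i\sigma}=e^{td_i\mu_i},$$
with $\sigma,\mu_i$ evaluated at $X'$. The same holds for $p''$ at $X''$. By Proposition 6,
$$t^{-1}\log|p'|\approx-d_i\varepsilon_i,\qquad t^{-1}\log|p''|\approx-d_i(\varepsilon_i-c).$$
Finally $\kappa_{11}p''+\kappa_{12}q''=p'$ and $|p'|\ll|p''|\ll1$. Hence $|\kappa_{21}|=|\kappa_{12}|\sim|p''|$. ∎

## 6. Proof of (A), (C) and (D)

### Step 1: raising along the reduced word

For $b\in\mathcal L$ and $c\in\mathbb R^m_{>0}$ put
$$b_0=b,\qquad b_k=e_{i_k}^{c_k}b_{k-1},\qquad\delta_k=\varepsilon_{i_k}(b_{k-1})-c_k>0.$$
Let $\Omega$ be the open set of pairs $(b,c)$ for which these are defined. The triangular change $(b,c)\mapsto(b,\delta)$ preserves measure, and we use either set of coordinates. By Section 5, each $\delta_k$ is locally a period of $b$ plus an integral linear form in $c$.

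By Fubini's theorem, for almost every $b$, almost every successive choice $\delta_k\in(0,\varepsilon_{i_k}(b_{k-1}))$ is allowed. In particular, the allowed $\delta$ have positive measure in every neighbourhood of $0$.

Put $b=[X]$, $X_0=X$ and $X_k=T^{c_k}_{i_k,t}X_{k-1}$. We now use $\approx$ for convergence in measure in $(X,\delta)$. By Proposition 7, $[X_l]\to b_l$ in measure, and $K\nu_u(tX_l)$ is within bounded distance of $Kg_t\kappa_1\cdots\kappa_l$.

Let $x_{-i}(\xi)$ be the root subgroup of $-\alpha_i$. Each $\kappa_k$ is $x_{-i_k}(\xi)$ times a bounded element of $B$, with $|\xi|$ comparable to $|(\kappa_k)_{21}|$. For bounded $\beta\in B$ and small $\xi$, we have $\beta x_{-i}(\xi)=x_{-i}(\xi')\beta'$, with $|\xi'|$ comparable to $|\xi|$ and $\beta'\in B$ bounded. Therefore
$$\kappa_1\cdots\kappa_l=x_{-i_1}(\xi_1)\cdots x_{-i_l}(\xi_l)\,\beta,\qquad t^{-1}\log|\xi_k|\approx-d_{i_k}\delta_k,$$
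with $\beta\in B$ bounded. Demazure modules are $B$-stable. Applying (5) at $X_l$ gives
$$t^{-1}\log|\Delta_{j,w}(\nu_u(tX_l))|\approx t^{-1}\log\big\|g_t\,x_{-i_1}(\xi_1)\cdots x_{-i_l}(\xi_l)|_{V_{j,w}}\big\|.\tag{13}$$

The matrix entries on the right are Laurent polynomials in $\Delta(g_t)$ and $\xi$. By Proposition 1, $(y_t(X),\delta)$ lies near a given hyperplane only on a set of asymptotically small measure. So the right side of (13) is asymptotic in measure to
$$\max_{I,J}\Big(I\cdot y_t-\sum_kJ_kd_{i_k}\delta_k\Big),\tag{14}$$
where $\Delta^I\xi^J$ runs over the monomials that occur.

Take first $w=1$, and then $l=m$ with $w=w_k$. We obtain Lipschitz piecewise linear maps $Y_l$ and $Z$, independent of $t$, such that
$$\mu(b_l)\approx Y_l(y_t(X),\delta),\qquad y_t(X_m)\approx Z(y_t(X),\delta).\tag{15}$$
The vectors $x_{-i_1}(\xi_1)\cdots x_{-i_l}(\xi_l)v_j$ span $V_{j,w_l}$, which is all of $V_j$ when $l=m$. So (10) gives, for $y\in\mathcal C$,
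$$Y_l(y,0)=h_l(y),\qquad Z(y,0)=(\lambda(y),0).\tag{16}$$

Call $y^0\in\operatorname{int}\mathcal C$ *generic* if distinct forms $I\cdot y$ in (14) take distinct values at $y^0$. Near $(y^0,0)$ only one exponent $I$ contributes to each maximum. Hence, near that point,
$$Z(y,\delta)=(\lambda(y),0)+\Gamma(\delta)\tag{17}$$
for some continuous function $\Gamma$.

For $(\omega_j,Y_l)$, the contributing monomial $\Delta^I$ is $\Delta_{j,w_l}$, by (16). Its right $T$-weight shows that it comes from the component of weight $w_l\omega_j$ in $x_{-i_1}(\xi_1)\cdots x_{-i_l}(\xi_l)v_j$. That component is nonzero whenever all $\xi_k\ne0$, because the product then lies in $Bw_lB$. It is therefore a monomial in $\xi$. Following the extremal weights gives its exponents, $J_k=(s_{i_{k+1}}\cdots s_{i_l}\omega_j,\alpha_{i_k}^\vee)$. Thus, near $(y^0,0)$,
$$Y_l(y,\delta)=h_l(y)-\sum_{k\le l}\delta_k\,s_{i_l}\cdots s_{i_{k+1}}\alpha_{i_k}.\tag{18}$$

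### Step 2: convergence

By (15) and (16), there is a constant $L$ such that
$$|h_l(y_t(X))-\mu(b_l)|\le L|\delta|+o(1)\tag{19}$$
in measure. The first term on the left does not depend on $\delta$, and the second does not depend on $t$.

Let $f_\eta(b)$ be the average of $\mu(b_l)$ over the allowed $\delta$ with $|\delta|<\eta$. Then (19) gives
$$|h_l(y_t(X))-f_\eta([X])|\le L\eta+o(1)$$
in measure. Since $\eta$ is arbitrary, $h_l(y_t)$ is Cauchy in measure, and its limit depends only on $[X]$.

The $h_l$ determine $y$. So $y_t(X)\approx y([X])$ for a measurable map $y$. Together with (9), this proves **(A)**. By Proposition 1,
$$y_*\mathrm{vol}=d\lambda\,da|_{\mathcal C}.\tag{20}$$

### Step 3: the limits are periods

Passing to the limit in (15) and (19) gives, almost everywhere on $\Omega$,
$$\mu(b_l)=Y_l(y(b),\delta),\qquad|h_l(y(b))-\mu(b_l)|\le L|\delta|.\tag{21}$$

For almost every $b^0$, the point $y(b^0)$ is generic, and (21) holds at $(b^0,\delta^0)$ for some arbitrarily small $\delta^0$. The functions $\mu(b_l)$ are continuous on $\Omega$. So the inequality in (21) gives $|y(b)-y(b^0)|=O(|\delta^0|)$ for almost all $b$ near $b^0$.

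Choose $\delta^0$ small enough. Then (17) and (18) apply at almost every point near $(b^0,\delta^0)$. Subtract the equations (18) for $l$ and $l-1$, and use $\mu(b_l)-\mu(b_{l-1})=c_l\alpha_{i_l}$. This gives
$$a_l(b)=c_l+\delta_l+\sum_{k<l}n_{lk}\delta_k,\qquad n_{lk}\in\mathbb Z.\tag{22}$$
The right side is locally a period of $b$ plus a linear form in $c$. The left side is independent of $c$, so that linear form vanishes.

Thus $a_l$ agrees almost everywhere near $b^0$ with a period. These local representatives agree on overlaps. They define $y$ analytically on an open conull set $\mathcal L^\circ$. Let $\mathfrak p^\circ$ be the union of the corresponding tori.

In period coordinates $y$ is locally linear. By (20) it is nonsingular, so it is a local diffeomorphism on $\mathcal L^\circ$.

### Step 4: the periods form a basis

We may now pass to the limit in the second relation of (15). Choose $(b^0,\delta^0)$ as above, with the additional almost-everywhere condition $b^0_m\in\mathcal L^\circ$. Near this point, (17) gives
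$$y(b_m)=(\lambda(b),0)+\Gamma(\delta).$$
Since $y$ is locally injective, $b_m$ depends locally only on $\lambda(b)$ and $\delta$.

Let $J$ be any period near $b^0$. By Section 5,
$$J(b)=J'(b_m)+\sum_ln_lc_l$$
for a period $J'$ and integers $n_l$. Fix $\delta$ and substitute (22). We obtain
$$J=\sum_ln_la_l+(\text{a function of }\lambda).$$
So the $m$ periods $a_l$ generate the rank $m$ lattice of (Q3), and hence form a basis. This holds almost everywhere, and therefore everywhere on $\mathcal L^\circ$ by local linearity. This proves **(C)**.

### Step 5: injectivity

By (C) and (Q3), the local diffeomorphism $y:\mathcal L^\circ\to\mathcal C$ locally preserves measure. If two distinct tori had the same image, $y_*\mathrm{vol}$ would have density at least two on an open set. This contradicts (20). The image is open, and it is conull by (20). This proves **(D)**. ∎

## 7. Proof of (B)

By (A), some sequence $t_k\to\infty$ gives convergence almost everywhere. So it suffices to prove the upper bound.

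Decomposing $f$, we may assume it is an eigenfunction for conjugation by $T$, since different eigencomponents have disjoint sets of monomials. Rescaling $z$ in (1) shows that $\nu_{tu}(tX)$ is $T$-conjugate to $\nu_u(tX)$ for $X\in\mathfrak p$. We can therefore work with
$$f_t(X)=t^{-1}\log|f(\nu_{tu}(tX))|,$$
which is plurisubharmonic on $\mathfrak g$ by (Q1).

**The $f_t$, $t\ge1$, are locally uniformly bounded above.** Let $X$ range over a bounded subset of $\mathfrak g$, and let $R$ be large. For $|z|\ge R$, a holomorphic gauge transformation $1+O(1/z)$ conjugates $X/(\pi z)-u$ to
$$\Lambda(z)=-u+\mu/(\pi z)+O(z^{-2})\in\mathfrak h.$$
The equation for $(tu,tX)$ becomes $F'=(it\Lambda+E)F$, where $E=O(z^{-2})$ is independent of $t$. Substituting $F=e^{Q}\exp(it\int\Lambda)$ gives
$$Q'=it[\Lambda,Q]+\frac{\mathrm{ad}\,Q}{e^{\mathrm{ad}\,Q}-1}E.$$

Work in the region $|\arg(z-2R)|\le2\pi/3$. Integrate each root component from infinity along whichever of the rays $z+e^{\pm i\pi/4}\mathbb R_+$ makes its exponential kernel at most one in modulus. Such a choice exists because $\alpha(\Lambda)=-\alpha(u)+O(1/R)$. Use either ray for the Cartan component.

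For large $R$ the resulting integral equation is a contraction, uniformly in $t$, and its solution satisfies $Q=O(1/z)$. Normalize $\int\Lambda=-uz+(\mu/\pi)\log z+O(1/z)$. The sector has opening greater than $\pi$, so we have constructed the canonical solution there. This solution and its inverse are $e^{O(t)}$ at $z=2R$.

The same construction works in the opposite sector. Continuation along $|z|=2R$ costs a factor $e^{O(t)}$. Hence the Stokes multipliers are bounded by $e^{O(t)}$, as required.

**The pointwise bound.** Fix $X^0\in\mathfrak p^\circ$ and $\gamma>f^{\rm trop}(y(X^0))$. By (A) and continuity of $y$, the set $\{f_t>\gamma\}$ has measure tending to zero in a small real ball about $X^0$. Using polar coordinates, choose for each $t$ a diameter on which its linear measure tends to zero.

On the complex disc with this diameter, $f_t$ is subharmonic and uniformly bounded above. It is at most $\gamma$ on a compact subset of the diameter of asymptotically full length. By Beurling's projection estimate, the harmonic measure of this subset, seen from the centre, tends to one. Therefore $\limsup f_t(X^0)\le\gamma$. This proves **(B)**. ∎
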